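\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tG}{\widetilde G}
\newcommand{\tg}{\widetilde{\mathfrak g}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Local limit theorem on groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compactly generated locally compact group of polynomial growth of degree $d\ge1$, and $\mu$ an aperiodic probability on $G$, possibly singular. We prove that $\mu^n(xQy)=O(n^{-d/2})$ for every compact set $Q$, uniformly in $x,y\in G$. No moment is required.

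When $G$ has no non-trivial compact normal subgroup and $\mu$ is centered with finite second moment, we prove the local limit theorem: $n^{d/2}\mu^n$ converges to a Haar measure. For singular measures on non-abelian groups, such theorems were known for nilpotent Lie groups and for Euclidean motions, under moment conditions of higher order.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Take two rigid motions of $\R^3$, and move a point by applying at each step one of them, chosen by a coin. After $n$ steps the point has at most $2^n$ possible positions. The central limit theorem describes them at scale $\sqrt n$. It does not give the probability of falling in a fixed ball, and there are obstructions to a clean answer: for instance, both motions might preserve a lattice.

Call a probability $\mu$ on a locally compact group {\it aperiodic} if its support generates a dense subgroup and is not contained in a coset of a proper closed normal subgroup. Let $\mu^n$ be its $n$-th convolution power. For rigid motions, aperiodicity and a second moment suffice.

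\begin{theorem}\label{thm motions}
Let $d\ge2$, and let $\mu$ be an aperiodic probability on $\R^d\rtimes SO(d)$ with $\int\|g(0)\|^2d\mu(g)<\infty$. There is a centered Gaussian density $p$ such that, for every $x_0\in\R^d$ and $f\in C_c(\R^d)$,
\[
\sup_{v\in\R^d}\left|n^{d/2}\int f(g(x_0)-v)\,d\mu^n(g)-p(v/\sqrt n)\int f\right|\longrightarrow0.
\]
\end{theorem}

What matters here is that the group has {\it polynomial growth}: the powers $V^n$ of a compact generating neighborhood have Haar measure of order $n^d$. Say that $\mu$ has {\it finite second moment} if the word length is in $L^2(\mu)$, and that it is {\it centered} if every continuous homomorphism to $\R$ has zero mean.

Let $N\ne\{e\}$ be a simply connected nilpotent Lie group, identified with its Lie algebra. Let $K$ be a compact Lie group acting on $N$ by automorphisms, and $\tG=N\rtimes K$. Call $G\subset\tG$ {\it standard} if it is a closed cocompact subgroup with dense projection to $K$. Let $N=N_1\supset\dots\supset N_{r+1}=\{0\}$ be the lower central series, and choose $K$-invariant subspaces $V_j$ with $N_j=V_j\oplus N_{j+1}$. Put
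\[
d=\sum_j j\dim V_j,\qquad D_t(z_1+\dots+z_r)=tz_1+\dots+t^rz_r\quad(z_j\in V_j).
\]
For $x=z\kappa$ with $z\in N$ and $\kappa\in K$, write $\bar x=z$. The following is our main result.

\begin{theorem}\label{thm llt}
Let $G$ be standard, with Haar measure $m$, and let $\mu$ be an aperiodic centered probability on $G$ with finite second moment. There is a strictly positive function $p\in C_0(N)$ such that, for every $f\in C_c(G)$,
\[
\sup_{x\in G}\left|n^{d/2}\int f(x^{-1}y)\,d\mu^n(y)-p\big(D_{1/\sqrt n}\,\bar x\big)\int f\,dm\right|\longrightarrow0.
\]
\end{theorem}

The function $p$ is a heat kernel, described in \S\ref{sub clt}. Losert \cite{Lo2,Lo3} proved that a compactly generated locally compact group of polynomial growth has a largest compact normal subgroup, and that the quotient embeds as a closed cocompact subgroup of some $N\rtimes K$. After shrinking $K$, the quotient is standard unless it is trivial. Hence:

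\begin{corollary}\label{cor llt}
Let $G$ be a compactly generated locally compact group of polynomial growth of degree $d\ge1$, and $\mu$ an aperiodic centered probability with finite second moment. There is a Haar measure $m$ such that $n^{d/2}\int f\,d\mu^n\to\int f\,dm$ for every $f\in C_c(G)$ invariant under the largest compact normal subgroup.
\end{corollary}

The invariance of $f$ cannot be omitted (Remark \ref{rem lamp}), and the second moment cannot be replaced by a lower one, already on $\R$.

The local limit problem on non-abelian groups goes back to the work of Kazhdan \cite{Kaz} and Guivarc'h \cite{Gu2} on motions of the plane; see the survey \cite{Br1}. On $\R^d$, Theorem \ref{thm llt} is due to Stone \cite{St}. Alexopoulos treated connected Lie groups of polynomial growth when $\mu$ has a continuous compactly supported density \cite{Al1}, and discrete groups when $\mu$ has finite support \cite{Al2}. Without a density, two families of groups are understood.
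\begin{enumerate}[(i)]
\item Simply connected nilpotent groups. After work of Breuillard \cite{Br2}, Diaconis and Hough \cite{DH}, and Hough \cite{Ho}, this case was settled by B\'enard and Breuillard \cite{BB}.
\item Euclidean motions. Varj\'u \cite{Va} proved the local limit theorem for the orbit of a point, in every dimension.
\end{enumerate}
Both \cite{BB} and \cite{Va} require a moment whose order grows with the dimension. As far as we know, the problem was open for general groups of polynomial growth, and the sufficiency of a second moment is new in both families. On the other hand, \cite{BB} and \cite{Va} allow a drift and \cite{Va} gives error terms, which Theorem \ref{thm llt} does not.

The first step towards Theorem \ref{thm llt} is an upper bound that needs neither centering nor moments.

\begin{theorem}\label{thm conc}
Let $G$ be a compactly generated locally compact group of polynomial growth of degree $d$, and $\mu$ an aperiodic probability on $G$. For every compact $Q\subset G$ there is $C>0$ such that
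\[
\mu^n(xQy)\le Cn^{-d/2},\qquad\forall\,n\ge1,\ \forall\,x,y\in G.
\]
\end{theorem}

By Corollary \ref{cor llt}, the exponent is sharp. For discrete groups and for regular densities, bounds of this type are due to Varopoulos; see \cite{VSC}.

Our argument has a parallel in the paper of Cirilo, Lima and Pujals \cite{CLP} on skew products in infinite measure. Following Kakutani \cite{Kak} and Wo\'s \cite{Wo}, they show that what is invariant under a random composition of maps is invariant under each of the maps. They then eliminate common invariant functions by studying their group of periods. Our walks are usually transient, so we work with the sequence $\mu^n*\phi$, $\phi\in C_c(G)$, instead of a single invariant function. At well chosen times it is almost invariant under each element of a dense subgroup, and we show that its group of {\it asymptotic periods} contains everything of size $o(\sqrt n)$. Like \cite{CLP}, we use a local bound whose constant is not sharp but is uniform in the starting point and the target. That is the role of Theorem \ref{thm conc}. We use no Fourier analysis. We also obtain exact return sequences for the associated skew products.

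\begin{corollary}\label{cor rat}
In Theorem \ref{thm llt}, assume $d\le2$. Then $F(\omega,x)=(\sigma\omega,\omega_0x)$, where $\sigma$ is the shift, is rationally ergodic on $(G^\N\times G,\mu^{\otimes\N}\times m)$. Its return sequence is $2p(0)\sqrt n$ if $d=1$, and $p(0)\log n$ if $d=2$.
\end{corollary}

Three other ingredients are borrowed. The commutator iteration in Lemma \ref{lem SK} is a variant of the Solovay--Kitaev algorithm \cite{DN}; estimates of that kind are also behind \cite{Va}. The passage from spread measures to decay in \S\ref{sec conc} is Nash's method, in the form of Coulhon and Saloff-Coste \cite{CSC}. Deducing a local theorem from a central one and a regularity estimate is a familiar scheme, see e.g. \cite{BH}.

Section \ref{sec prelim} collects the tools. Theorem \ref{thm conc} is proved in \S\ref{sec conc}, asymptotic periods are studied in \S\ref{sec periods}, and Theorem \ref{thm llt} is proved in \S\ref{sec llt}. Theorem \ref{thm motions} and Corollary \ref{cor rat} are deduced in \S\ref{sec cons}.

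\section{Notation and preliminaries}\label{sec prelim}

From now on $G\subset\tG$ is standard. We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ that depends only on the fixed data (groups, measure, compact sets, test function), and $a\asymp b$ if $a\lesssim b\lesssim a$. The identity component of $H$ is $H^\circ$, and $[x,y]=xyx^{-1}y^{-1}$. We put $(g\cdot f)(x)=f(g^{-1}x)$ and $\nu*f=\int g\cdot f\,d\nu(g)$. The image of $\nu$ under inversion is $\check\nu$.

The letter $S$ always denotes a finite symmetric set containing $e$, and $S^R$, $R\ge1$, is the set of products of at most $R$ of its elements. Enlarging $S$ absorbs a constant factor in $R$.

\subsection{Large scale geometry}

Fix $K$-invariant Euclidean norms on the $V_j$ and on $V_0=\operatorname{Lie}K$. Their orthogonal sum is $\tg=\operatorname{Lie}\tG$. For $z\in N$, let $\|z\|_*=\max_j\|z_j\|^{1/j}$. Let $|x|$ be the word length on $\tG$ for a compact symmetric generating neighborhood, and $B(R)=\{|x|\le R\}$. We recall some classical facts \cite{Gu1,Br3}.

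We have $1+|x|\asymp1+\|\bar x\|_*$, and on $G$ this is comparable to the word length of $G$. In particular $\|\Ad x\|\lesssim(1+|x|)^r$. The groups $G$ and $\tG$ are unimodular, and their balls have volume $\asymp R^d$. Hence, for $t,R\ge1$,
\begin{equation}\label{cover}
B(tR)\text{ is covered by }\lesssim t^d\text{ left translates of }B(R).
\end{equation}
The group laws $z\cdot_tw=D_{1/t}\big((D_tz)(D_tw)\big)$ are polynomial, and their coefficients converge as $t\to\infty$. The limit $N_\infty=(N,\cdot_\infty)$ is a graded nilpotent group whose Lie algebra is generated by $V_1$. The group $K$ acts by automorphisms for all these laws.

Normalize the Lebesgue measure $dz$ on $N$ so that $\tG/G$ has volume one for $dz\,d\kappa$ and $m$, where $d\kappa$ is the Haar probability of $K$. Then, for $K$-invariant $\psi\in C_c(N)$,
\begin{equation}\label{riemann}
\lim_{R\to\infty}R^{-d}\int_G\psi(D_{1/R}\,\bar x)\,dm(x)=\int\psi\,dz.
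\end{equation}
Indeed, the integrand changes by $o(1)$ when $x$ is replaced by $yx$ with $y$ in a compact subset of $\tG$, and we may integrate over $y\in\tG/G$.

\subsection{Dense subgroups}

Let $\Gamma$ be any dense subgroup of $G$. Put $G_0=G\cap\tG^\circ$ and $\Gamma_0=\Gamma\cap\tG^\circ$. We regard $\tG$ as a real algebraic matrix group.

\begin{lemma}\label{lem zariski}
Every closed finite index subgroup of $G_0$ is Zariski dense in $\tG^\circ$. If $L$ is a closed normal subgroup of $G$, then $L^\circ$ is normal in $\tG$.
\end{lemma}

\begin{proof}
Let $Z$ be the Zariski closure of such a subgroup. Its projection to $K^\circ$ is a dense semialgebraic subgroup, so it is $K^\circ$. Thus $Z/(Z\cap N)$ is compact, and $Z\cap N$ is cocompact in $N$. Being algebraic, $Z\cap N$ is connected, so it equals $N$. This proves the first claim. The Lie algebra of $L$ is then invariant under $G\tG^\circ=\tG$.
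\end{proof}

Write $K^\circ=K_sT$, with $K_s=[K^\circ,K^\circ]$ and $T$ a central torus. Write $N=N'\oplus N''$, where $N'$ is the subgroup fixed by $K^\circ$ and $N''=[V_0,N]$ is the invariant complementary subspace. Accordingly, $V_1=V'\oplus V''$. Since $[N',N'']\subset N''$, the subalgebra $M$ generated by $N''$ is an ideal of $\tg$. Hence
\[
P=M\rtimes K_s
\]
is a closed connected normal subgroup of $\tG$. Its Lie algebra satisfies $[\tg,\fp]=\fp$, because $[V_0,N'']=N''$ and $K_s$ is semisimple. Also $\tG^\circ=(N'\times T)P$. So $\tG^\circ/P$ is nilpotent, and the image of $T$ in it is central. Let $P_\varepsilon=\exp\{X\in\fp:\|X\|\le\varepsilon\}$.

Outside $P$, approximation by short words of $\Gamma$ can be very poor, as for Liouville subgroups of $\R$. Inside $P$ this does not happen.

\begin{lemma}\label{lem SK}
The following hold.
\begin{enumerate}[(a)]
\item $P\subset G$, and $\Gamma\cap P$ is dense in $P$.
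\item Given $\alpha>0$ and a compact $W\subset P$, there is $S\subset\Gamma$ such that $W\subset(S^{\varepsilon^{-\alpha}}\cap P)P_\varepsilon$ for all $0<\varepsilon\le1$.
\item Given a finite $F\subset\Gamma$ and a compact $W\subset P$, there is $S\subset\Gamma$ such that $(F\cup W)^R\subset S^RP_1$ for all $R$. There are also $S\subset\Gamma$ and a compact $V\subset G$ such that $G\cap B(R)\subset S^RV$ for all $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) and (b) we may assume $b=\dim P>0$.

(a) By Lemma \ref{lem zariski}, $\mathfrak g=\operatorname{Lie}G$ is an ideal of $\tg$. The group $G_0/G^\circ$ is finitely generated of polynomial growth, so it is virtually nilpotent \cite{Gr}. Since $G^\circ$ acts trivially on $\tg/\mathfrak g$, Zariski density shows that $\tG^\circ$ acts on $\tg/\mathfrak g$ through a nilpotent group. So $\tg/\mathfrak g$ is nilpotent, and $\fp=[\tg,\fp]$ gives $\fp\subset\mathfrak g$.

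Let $U$ be a neighborhood of $e$ in $K^\circ$. Since $\Gamma_0$ projects densely to the connected group $K^\circ$, it is generated by its elements with $K$-component in $U$. Let $\mathfrak q$ be the sum of the spaces $(\Ad\gamma-1)\fp$ over these elements. Then $\Gamma_0$, hence $\tG^\circ$, preserves $\mathfrak q$ and acts trivially on $\fp/\mathfrak q$. So $\mathfrak q=\fp$. We can therefore choose $\gamma_1,\dots,\gamma_b\in\Gamma_0$, with $K$-components in $U$, for which
\[
\Psi:P^b\to P,\qquad\Psi(x_1,\dots,x_b)=[\gamma_1,x_1]\cdots[\gamma_b,x_b]
\]
is a submersion at the identity. In particular $[G_0,P]=P$, so $P$ lies in every term of the lower central series of $G_0$. The corresponding terms for $\Gamma_0$ are dense in them, and are eventually contained in $P$. This proves (a).

(b) Fix $\lambda\in(0,1)$ with $4b+1\le\lambda^{-\alpha}$. Take $U$ so small that $\|\Ad\kappa-1\|\le\lambda/4b$ for $\kappa\in U$, and choose $\gamma_i=z_i\kappa_i$ as above. The map $\Ad\gamma_i-\Ad\kappa_i$ sends each $V_j$, $j\ge0$, into $\bigoplus_{l>j}V_l$. Multiply the norm of $V_j$ by $\tau^j$, with $\tau$ small. For the new norm,
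\[
\|\Ad\gamma_i-1\|\le\lambda/2b.
\]
It suffices to prove (b) for this norm, and for $W$ a neighborhood of $e$.

Let $\varepsilon_k=\lambda^k\varepsilon_0$, with $\varepsilon_0$ small. By (a), there is $S\subset\Gamma$ containing the $\gamma_i$ such that
\begin{equation}\label{SK induction}
W\subset\big(S^{(4b+1)^k}\cap P\big)P_{\varepsilon_k}
\end{equation}
holds for $k=0$. Assume it holds for $k$, and write $g\in W$ as $wh$ accordingly. Since $\Psi$ is a submersion, $h=\Psi(x_1,\dots,x_b)$ with $x_i\in P_{C\varepsilon_k}\subset W$. By (\ref{SK induction}), $x_i=w_i\exp Y_i$ with $w_i\in S^{(4b+1)^k}\cap P$ and $\|Y_i\|\le\varepsilon_k$. Taylor's formula gives
\[
\log\big(\Psi(w_1,\dots,w_b)^{-1}h\big)=\sum_i(\Ad\gamma_i-1)Y_i+O(\varepsilon_k^2),
\]
with constants independent of $k$, $\varepsilon_0$ and $S$. If $\varepsilon_0$ is small, the right side has norm at most $\lambda\varepsilon_k$. The word $w\Psi(w_1,\dots,w_b)$ has length at most $(4b+1)^{k+1}$, so (\ref{SK induction}) holds for $k+1$. As $(4b+1)^k\lesssim\varepsilon_k^{-\alpha}$, (b) follows.

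(c) The set $P_1(F\cup W)$ lies in finitely many left $\Gamma$-translates of compact subsets of $P$. By (a), it lies in $SP_1$ for some $S\subset\Gamma$. Now iterate. Likewise, a compact generating neighborhood $V$ of $G$ satisfies $V^2\subset SV$ for some $S\subset\Gamma$.
\end{proof}

The group $\Gamma$ need not contain a lattice. The next lemma gives a substitute. Define normal subgroups of $\tG$ by $M_1=V''\oplus N_2$, and $M_j=N_j$ for $j\ge2$. For an integer vector $a=(a_{ji})$, with $1\le j\le r$ and $1\le i\le\dim V_j$, put $\|a\|_*=\max|a_{ji}|^{1/j}$. There are $\asymp R^d$ vectors with $\|a\|_*\le R$.

\begin{lemma}\label{lem grid}
There are $S\subset\Gamma$ and elements $g(a)\in\Gamma P$ such that:
\begin{enumerate}[(a)]
\item $g(a)\in S^RP_1$ whenever $\|a\|_*\le R$.
\item For each compact $Q\subset\tG$, the number of $a$ with $g(a)\in xQy$ is bounded, uniformly in $x,y\in\tG$.
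\item Each $z\in M_j$ equals $g(a)v$, with $g(a)\in M_j$, $\|a\|_*\lesssim1+|z|$ and $|v|\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi(x)$ be the $V'$-component of $\bar x$. Then $\chi:\tG^\circ\to V'$ is a homomorphism that vanishes on $P$. Choose $\gamma_1,\dots,\gamma_q\in\Gamma_0$ whose images form a basis of $V'$, and write
\begin{equation}\label{screw}
\gamma_i\in c_{1i}t_iP,\qquad c_{1i}\in N',\ t_i\in T.
\end{equation}
Let $c_{1i}$, $i>q$, be a basis of $V''\subset P$. The $c_{1i}$ project to a basis of $N/N_2$. So for $j\ge2$ there are $j$-fold commutators $c_{ji}$ of them that project to a basis of $N_j/N_{j+1}$. Define
\[
z(a)=\prod_{j=1}^r\prod_ic_{ji}^{a_{ji}},\qquad t(a)=\prod_{i\le q}t_i^{a_{1i}},\qquad g(a)=z(a)t(a).
\]

(a) In a finitely generated nilpotent group, the $k$-th power of a fixed $j$-fold commutator has length $\lesssim|k|^{1/j}$. So $z(a)$ is a word of length $\lesssim\|a\|_*$ in the $c_{1i}^{\pm1}$, and the exponent sum of $c_{1i}$ in it is necessarily $a_{1i}$. Since $T$ centralizes $N'$, we may distribute the factors of $t(a)$ along this word. This writes $g(a)$ as a word of the same length in the $(c_{1i}t_i)^{\pm1}$, $i\le q$, and in $T$-conjugates of the $c_{1i}^{\pm1}$, $i>q$. Apply (\ref{screw}) and Lemma \ref{lem SK}(c).

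(b) If $g(a),g(a')\in xQy$, then $h=g(a)g(a')^{-1}\in xQQ^{-1}x^{-1}$. Conjugation by $\tG$ preserves $\|\chi(h)\|$, so there are boundedly many choices of $(a_{1i})_{i\le q}$. Suppose that $a$ and $a'$ agree in these coordinates, and in all coordinates with first index less than $j$. Then $h\in N_j$, and its class modulo $N_{j+1}$ is $\sum_i(a_{ji}-a'_{ji})c_{ji}$. Conjugation acts isometrically on $N_j/N_{j+1}$, so this class is bounded. Thus there are boundedly many choices at each step $j=1,\dots,r$.

(c) Let $z\in M_j$. Choose integers $a_{ji}$ and a bounded $v_j\in V_j\cap M_j$ such that $z=\big(\prod_ic_{ji}^{a_{ji}}\big)z'v_j$ with $z'\in N_{j+1}$. When $j=1$, we take $a_{1i}=0$ for $i\le q$, so that $t(a)=e$. We have $|a_{ji}|\lesssim(1+|z|)^j$ and $|z'|\lesssim1+|z|$. Repeat with $z'$.
\end{proof}

Let $L_0=G$, and let $L_j$ be the closure of $\Gamma P\cap M_j$ for $1\le j\le r+1$. These are closed normal subgroups of $G$, decreasing to $L_{r+1}=\{e\}$. By Lemma \ref{lem zariski}, each $L_j^\circ$ is normal in $\tG$.

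\begin{lemma}\label{lem chain}
$[L_j^\circ,N]\subset L_{j+1}$ for $0\le j\le r$.
\end{lemma}

\begin{proof}
Let $\fl_j=\operatorname{Lie}L_j$, and assume first $j\ge1$. Since $T$ is central modulo $P$, it normalizes $\Gamma P\cap N$. By (\ref{screw}) and $V''\subset P$, so does every $c_{1i}$. Hence $[c_{1i},\Gamma P\cap M_j]\subset\Gamma P\cap M_{j+1}$, and $c_{1i}$ acts trivially on $\fl_j/\fl_{j+1}$. The $c_{1i}$ generate a Zariski dense subgroup of $N$. So $N$ acts trivially on $\fl_j/\fl_{j+1}$, and thus on $L_j^\circ/L_{j+1}^\circ$.

Now let $j=0$. A commutator of elements of $\Gamma_0$ lies in $\Gamma\cap M_1K_s\subset L_1K_s$. The group $L_1K_s=L_1P$ is closed and normal in $G$, and it contains $[G_0,G_0]$. So $G_0$, hence $\tG^\circ$, acts trivially on $\mathfrak g/\operatorname{Lie}(L_1K_s)$. It follows that $[G^\circ,N]\subset L_1K_s\cap N=L_1$.
\end{proof}

\subsection{Energy}

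For an aperiodic $\mu$, define
\[
\varrho=\sum_{i\ge1}2^{-i}\,\check\mu^i*\mu^i,\qquad\mathcal E(f)=\frac12\int\|g\cdot f-f\|_2^2\,d\varrho(g).
\]
Expanding the square gives $\mathcal E(f)=\sum_i2^{-i}(\|f\|_2^2-\|\mu^i*f\|_2^2)$. The sums below then telescope, and
\begin{equation}\label{telescope}
\sum_{k\ge n}\mathcal E(\mu^k*f)\le2\|\mu^n*f\|_2^2.
\end{equation}
This is the quantitative form of the principle that invariance under the random composition forces invariance under each map.

\begin{lemma}\label{lem dense}
Almost surely, independent samples $s_1,s_2,\ldots$ of $\varrho$ generate a dense subgroup of $G$.
\end{lemma}

\begin{proof}
The closure of this subgroup is almost surely the closed subgroup $H$ generated by the sets $(\supp\mu)^{-i}(\supp\mu)^i$. Fix $s\in\supp\mu$. The groups $H_i=s^{-i}Hs^i$ decrease and have the same dimension, so they all contain $H^\circ$. Suppose there is $h\in H\setminus H_1$, and let $h_i=s^{-i}hs^i\in H_i\setminus H_{i+1}$. The $2^n$ products $h_0^{\epsilon_0}\cdots h_{n-1}^{\epsilon_{n-1}}$, $\epsilon_i\in\{0,1\}$, have length $\lesssim n$. They lie in distinct cosets of $H^\circ$, so they are uniformly separated. This contradicts polynomial growth.

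Thus $\supp\mu$ normalizes $H$, and $H$ is normal in $G$. Since $\supp\mu\subset sH$, aperiodicity gives $H=G$.
\end{proof}

\subsection{The central limit theorem}\label{sub clt}

Central limit theorems on groups of this kind go back to Raugi \cite{Ra}. We prove the version we need by the usual method of perturbed test functions.

\begin{lemma}\label{lem clt}
Let $\mu$ be as in Theorem \ref{thm llt}. There is a $K$-invariant, left-invariant operator $\mathcal L=\frac12\sum_{i\ge1}Y_i^2+Y_0$ on $N_\infty$, where $(Y_i)_{i\ge1}$ is a basis of $V_1$ and $Y_0\in V_2$, with the following property. Let $p_t$ be the law at time $t$ of the diffusion generated by $\mathcal L$ and started at $0$. If $k_n/n\to t$, then the images of $\mu^{k_n}$ and $\check\mu^{k_n}$ under $x\mapsto D_{1/\sqrt n}\,\bar x$ converge weakly to $p_t$ and $\check p_t$.
\end{lemma}

\begin{proof}
Let $\eta\kappa$ have law $\mu$, with $\eta\in N$ and $\kappa\in K$. In a finite-dimensional orthogonal representation of $K$, a vector fixed by $\E\kappa$ is fixed by almost every $\kappa$, by strict convexity. It is then fixed by $K$. So $1-\E\kappa$ is invertible on the complement of the $K$-fixed vectors.

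The $K$-fixed part of $\eta_1$ is given by a homomorphism, so it has zero mean. Hence there is $v\in V_1$ with $\E\eta_1=(1-\E\kappa)v$. Conjugating the walk by $v\in N$ does not change rescaled limits, so we may assume $\E\eta_1=0$.

View elements of $N$ as left-invariant vector fields on $N_\infty$. The operator $\mathcal A=\E[\frac12\eta_1^2+\eta_2]$ lies in the finite-dimensional space of left-invariant operators homogeneous of degree two, on which $K$ acts. Let $\mathcal L$ be its $K$-average, and solve $\mathcal A-\mathcal L=(1-\E\kappa)\mathcal B$ in this space. The kernel of the $K$-averaged covariance of $\eta_1$ is a $K$-invariant subspace of $V_1$, to which $\eta_1$ is almost surely orthogonal. The transitive affine action of $\tG$ on this subspace has a point fixed by a conjugate of $G$. By cocompactness the subspace is zero, so $\mathcal L$ has the stated form.

The rescaled walk is a Markov chain on $N\times K$ with operator
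\[
T_nF(z,\theta)=\E F\big(z\cdot_{\sqrt n}D_{1/\sqrt n}\,\theta(\eta),\ \theta\kappa\big).
\]
Let $f\in C_c^\infty(N)$. Expand $y\mapsto f(z\cdot_{\sqrt n}y)$ at $0$, to second order in $y_1$ and first order in $y_2$. The remainder is $O(\min\{\|y\|_*^2,\|y\|_*^3\})$, uniformly in $z$ and $n$. Since $\E\eta_1=0$ and $\E\|\eta\|_*^2<\infty$, dominated convergence gives $n(T_n-1)f\to(\theta\mathcal A)f$ uniformly. Hence $f_n(z,\theta)=f(z)+\frac1n(\theta\mathcal B)f(z)$ satisfies
\[
f_n\to f\quad\text{and}\quad n(T_n-1)f_n\to\mathcal Lf\qquad\text{uniformly.}
\]
The measures $p_t$ have all moments, so the semigroup of $\mathcal L$ preserves the Schwartz space. That space, and therefore $C_c^\infty(N)$, is a core. The Trotter--Kurtz theorem \cite[Theorem 1.6.5]{EK} says that the displayed convergence on a core implies $T_n^{\lfloor nt\rfloor}f\to e^{t\mathcal L}f$ for all $f\in C_0(N)$, uniformly in space and in bounded $t$. This proves the claim for $\mu$.

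The same argument gives a $K$-invariant limit for $\check\mu$. Since $\overline{x^{-1}}$ lies in the $K$-orbit of $\bar x^{-1}$, this limit is $\check p_t$.
\end{proof}

\section{Concentration: proof of Theorem \ref{thm conc}}\label{sec conc}

We may assume $d\ge1$ and, after dividing by the largest compact normal subgroup, that $G$ is standard. The theorem rests on the following fact.

\begin{lemma}\label{lem spread}
Let $\Gamma$ be dense in $G$, and $Q\subset G$ compact. There are $S\subset\Gamma$ and probabilities $\nu_R$ on $S^R$ such that $\nu_R(xQy)\lesssim R^{-d}$ for all $R\ge1$ and $x,y\in G$.
\end{lemma}

We first deduce the theorem. Fix $0\le\phi\in C_c(G)$. We claim that, for every probability $\pi$ on $G$ and every $R\ge1$, the function $f=\pi*\phi$ satisfies
\begin{equation}\label{nash}
\|f\|_2^2\lesssim R^2\mathcal E(f)+R^{-d},
\end{equation}
with a constant independent of $\pi$.

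Let $A_l\subset G^l$ be the set of tuples $(s_1,\dots,s_l)$ with the following property: for every $R\ge1$, some probability $\nu$ on the words of length at most $lR$ in the $s_i^{\pm1}$ satisfies $\nu(x(\supp\phi)^{-1}y)\le lR^{-d}$ for all $x,y$. By Lemmas \ref{lem dense} and \ref{lem spread}, some $A_l$ has outer $\varrho^{\otimes l}$-measure $c>0$. Fix this $l$. Given $f$, Markov's inequality provides a tuple in $A_l$ with
\[
\|s_i\cdot f-f\|_2^2\le4l\,\mathcal E(f)/c,\qquad i=1,\dots,l.
\]
The corresponding $\nu$ satisfies $\|\nu*f\|_\infty\le l\|\phi\|_\infty R^{-d}$. Since $\|f\|_1=\|\phi\|_1$, we get
\[
\|f\|_2^2=\frac12\int\|g\cdot f-f\|_2^2\,d\nu(g)+\langle\nu*f,f\rangle\lesssim R^2\mathcal E(f)+R^{-d},
\]
which is (\ref{nash}).

The sequence $b_n=\|\mu^n*\pi*\phi\|_2^2$ is non-increasing and at most $\|\phi\|_2^2$. Average (\ref{nash}) over the times $n\le k<2n$ and use (\ref{telescope}):
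\[
b_{2n}\le CR^2b_n/n+CR^{-d}.
\]
For large $n$, choose $R$ with $CR^2/n=2^{-d}$. Then $b_{2n}\le2^{-d}b_n+C'n^{-d/2}$, and so $b_n\lesssim n^{-d/2}$, uniformly in $\pi$. The same holds for $\check\mu$.

Choose $\phi$ such that $\langle h\cdot\phi,\phi\rangle\ge1$ for $h\in Q$. With $k=\lfloor n/2\rfloor$ and $n\ge2$,
\[
\mu^n(xQy)\le\int\langle x^{-1}gy^{-1}\cdot\phi,\phi\rangle\,d\mu^n(g)
=\big\langle\mu^{k}*(y^{-1}\cdot\phi),\check\mu^{n-k}*(x\cdot\phi)\big\rangle\lesssim n^{-d/2}.
\]
This is Theorem \ref{thm conc}.

\begin{proof}[Proof of Lemma \ref{lem spread}]
If $P$ is trivial, Lemma \ref{lem grid} gives the result. Otherwise, let $\mathcal F$ be the span of the matrix entries of $\tG$ restricted to $P$, with any norm. It is a finite-dimensional space of analytic functions on a connected manifold. By the standard sublevel estimate (see \cite[Proposition 3.4]{KM}), there is $\beta>0$ such that
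\begin{equation}\label{sublevel}
m_P\{g\in(P_1)^3:|F(g)|\le t\|F\|\}\lesssim t^\beta,\qquad\forall\,F\in\mathcal F\setminus\{0\},\ \forall\,t>0,
\end{equation}
where $m_P$ is the Haar measure of $P$. Put $\varepsilon=R^{-d/\beta}$.

Let $a$ be uniform on $\{\|a\|_*\le R\}$, and let $v$ be an independent uniform element of $P_1$. By Lemma \ref{lem grid}(a) and Lemma \ref{lem SK}(b) with $\alpha=\beta/d$, there is $S\subset\Gamma$, independent of $R$, for which we can choose
\[
\gamma(a)\in S^R\cap g(a)P_\varepsilon,\qquad w(v)\in S^R\cap vP_\varepsilon.
\]
Let $\nu_R$ be the law of $\gamma(a)w(v)\in S^{2R}$. We bound $\nu_R(xQy)$ in two ways, according to how much $y$ distorts $P$.

\medskip
\noindent{\bf Case 1.} $\|\Ad y|_\fp\|\le1/\varepsilon$.

Fix $v$ and let $y'=yw(v)^{-1}$. Then $y'P_\varepsilon y'^{-1}$ lies in a fixed compact set $W$. If $\gamma(a)\in xQy'$, then $g(a)\in xQWy'$. By Lemma \ref{lem grid}(b), this has probability $\lesssim R^{-d}$.

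\medskip
\noindent{\bf Case 2.} $\|\Ad y|_\fp\|>1/\varepsilon$.

The entries of the map $g\mapsto ygy^{-1}$ on $P$ belong to $\mathcal F$, and its derivative at $e$ is $\Ad y|_\fp$. So some entry $F$ has $\|F\|\gtrsim1/\varepsilon$. Fix $a$, and suppose that $\gamma(a)w_0\in xQy$ for some value $w_0$ of $w(\cdot)$. If also $\gamma(a)w(v)\in xQy$, then $yw_0^{-1}w(v)y^{-1}\in Q^{-1}Q$, so $|F(w_0^{-1}w(v))|\lesssim1$. On compact sets $F$ has Lipschitz constant $\lesssim\|F\|$. Therefore
\[
|F(w_0^{-1}v)|\lesssim1+\varepsilon\|F\|\lesssim\varepsilon\|F\|.
\]
By (\ref{sublevel}), this has probability $\lesssim\varepsilon^\beta=R^{-d}$.
\end{proof}

We record two consequences. First, if $\pi$ is a finite positive measure and $h$ is bounded and supported in a fixed compact set, then
\begin{equation}\label{ultra}
\|\mu^n*\pi*h\|_\infty\lesssim n^{-d/2}\,\pi(G)\,\|h\|_\infty.
\end{equation}
The second is a classical property of heat kernels, which is now quick to check.

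\begin{lemma}\label{lem density}
For $t>0$, the measure $p_t$ has a strictly positive density in $C_0(N)$.
\end{lemma}

\begin{proof}
Let $U=\zeta\cdot_\infty\{\|z\|_*<\delta\}$. For large $n$, the set of $x$ with $D_{1/\sqrt n}\,\bar x\in U$ lies in a left translate of $B(C\delta\sqrt n)$. By (\ref{cover}), Theorem \ref{thm conc} and Lemma \ref{lem clt}, $p_t(U)\lesssim t^{-d/2}\delta^d$. So $p_t$ has a bounded density, and $p_t=p_{t/2}*p_{t/2}\in C_0(N)$. Since $V_1$ generates the Lie algebra, $p_t$ has full support by the support theorem \cite{SV}. Thus $\{p_{t/2}>0\}$ is open and dense, and the convolution is positive everywhere.
\end{proof}

\section{Asymptotic periods}\label{sec periods}

Fix $0\le\phi\in C_c(G)$ with $\int\phi\,dm=1$. For a compact symmetric neighborhood $O$ of $e$ in $G$, let $\omega_O(x)=\sup_{v\in O}|\phi(xv)-\phi(x)|$. As $O$ shrinks to $e$, $\omega_O$ tends to zero uniformly, with support in a fixed compact set. For every finite signed measure $\pi$,
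\begin{equation}\label{right}
|\pi*\phi(xv)-\pi*\phi(x)|\le|\pi|*\omega_O(x),\qquad\forall\,v\in O.
\end{equation}
So $\mu^n*\phi$ is regular on the right at small scales, while (\ref{telescope}) controls it on the left along a dense subgroup. The next lemma joins these two facts.

\begin{lemma}\label{lem periods}
Let $R_n\to\infty$, and let $u_n=\pi_n*\phi$, where the $\pi_n$ are probabilities on $G$. Assume that:
\begin{enumerate}[(i)]
\item $\lim_{A\to\infty}\limsup_n\pi_n\{|x|>AR_n\}=0$, and
\item there is a dense subgroup $\Gamma\subset G$ such that $\|\gamma\cdot u_n-u_n\|_2=O(R_n^{-1-d/2})$ for each $\gamma\in\Gamma$.
\end{enumerate}
Then
\[
\lim_{\delta\to0}\limsup_{n\to\infty}\sup_{g\in G\cap B(\delta R_n)}\|g\cdot u_n-u_n\|_1=0.
\]
\end{lemma}

\begin{proof}
Call a sequence $(g_n)$ in $G$ {\it short} if $|g_n|=o(R_n)$, and a {\it period} if $\|g_n\cdot u_n-u_n\|_1\to0$. Periods form a group. By a diagonal argument, it suffices to show that every short sequence is a period. Since $u_n$ and its translates are probability densities, (i) shows that $(g_n)$ is a period as soon as
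\begin{equation}\label{local period}
\int_{|x|\le AR_n}|u_n(g_nx)-u_n(x)|\,dm(x)\to0\qquad\text{for every }A>0.
\end{equation}

\medskip
\noindent{\bf Part 1.} If $S\subset\Gamma$ is fixed and $g_n\in S^{l_n}$ with $l_n=o(R_n)$, then $(g_n)$ is a period.

By (ii), $\|g_n^{-1}\cdot u_n-u_n\|_2=o(R_n^{-d/2})$. The Cauchy--Schwarz inequality gives (\ref{local period}).

\medskip
\noindent{\bf Part 2.} Let $L$ be a closed subgroup of $G$ whose short sequences are periods. Suppose that, for every $A$ and every $x\in G\cap B(AR_n)$,
\[
g_nx=wxv\qquad\text{with }w\in L,\ v\in G,
\]
where $|w|=o(R_n)$ and $v\to e$, uniformly in $x$. Then $(g_n)$ is a period.

Fix $A$. Choose $\rho_n\to\infty$ with $\sup_x|w|=o(\rho_n)$ and $\rho_n=o(R_n)$. Let $\sigma_n$ be the probability on $L$ whose density for the left Haar measure $m_L$ is proportional to $e^{-|h|/\rho_n}$. By (\ref{cover}),
\[
m_L(L\cap B(t\rho_n))\lesssim t^d\,m_L(L\cap B(\rho_n)),\qquad t\ge1.
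\]
Hence $\sigma_n\{|h|>\sqrt{\rho_nR_n}\}\to0$. The assumption on $L$ then shows that $U_n=\sigma_n*u_n$ satisfies $\|U_n-u_n\|_1\to0$.

By the choice of $\sigma_n$,
\[
e^{-|w|/\rho_n}U_n(y)\le U_n(wy)\le e^{|w|/\rho_n}U_n(y),\qquad\forall\,w\in L,\ \forall\,y\in G.
\]
Let $O_n$ shrink to $e$ and contain all the $v$'s. Taking $y=xv$ and using (\ref{right}), we get for $|x|\le AR_n$ and large $n$
\[
|U_n(g_nx)-U_n(x)|\le o(1)\,U_n(x)+2\,\sigma_n*\pi_n*\omega_{O_n}(x).
\]
The integral of the right side tends to zero. This proves (\ref{local period}).

\medskip
\noindent{\bf Part 3.} Bounded sequences in $P$ are periods.

Apply Lemma \ref{lem SK}(b) with $\varepsilon_n=R_n^{-r-1}$ and $\alpha=1/(2r+2)$. It writes such a sequence as $\gamma_nh_n$, with $\gamma_n\in S^{\sqrt{R_n}}$ and $h_n\in P_{\varepsilon_n}$. The first factor is a period by Part 1. For $|x|\le AR_n$ we have $\|\Ad x\|=O(R_n^r)$, so $x^{-1}h_nx\to e$ uniformly. The second factor is thus a period by Part 2, with $L=\{e\}$.

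In particular, constant sequences in $\Gamma P$ are periods. By Lemma \ref{lem grid}(a), so is $(g(a_n))$ whenever $\|a_n\|_*=o(R_n)$.

\medskip
\noindent{\bf Part 4.} For $j=r+1,r,\dots,0$, the short sequences in $L_j$ are periods.

This is trivial for $j=r+1$. Assume it for $j+1$.

First let $g_n\to e$ in $L_j$. For large $n$, $g_n\in L_j^\circ$. For $x=z\kappa\in G\cap B(AR_n)$ we have
\[
g_nx=wxv,\qquad w=[g_n,z],\quad v=\kappa^{-1}g_n\kappa.
\]
Here $v\in L_j^\circ\subset G$ tends to $e$ uniformly, and $w\in L_{j+1}$ by Lemma \ref{lem chain}. Write $g_n=y_n\theta_n$ with $y_n\in N$ and $\theta_n\in K$, so that $w=y_n\,\theta_n(z)\,y_n^{-1}z^{-1}$. Now $D_{1/R_n}z$ is bounded, $y_n\to0$, $\theta_n\to e$, and the rescaled group laws converge. So $D_{1/R_n}w\to0$ uniformly, that is, $|w|=o(R_n)$. By Part 2, $(g_n)$ is a period.

It follows that for each $\varepsilon>0$ there is a neighborhood $O$ of $e$ in $L_j$ with $\limsup_n\sup_{g\in O}\|g\cdot u_n-u_n\|_1\le\varepsilon$. A compact subset of $L_j$ is covered by finitely many sets $\gamma O$ with $\gamma\in\Gamma P\cap L_j$. Hence bounded sequences in $L_j$ are periods.

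Finally, let $(g_n)$ be short in $L_j$. If $j\ge1$, Lemma \ref{lem grid}(c) gives $g_n=g(a_n)v_n$, with $g(a_n)\in L_j$, $\|a_n\|_*=o(R_n)$, and $v_n$ bounded in $L_j$. If $j=0$, Lemma \ref{lem SK}(c) gives $g_n\in S^{o(R_n)}V$. In both cases $(g_n)$ is a product of two periods.

Since $L_0=G$, the lemma is proved.
\end{proof}

\section{Local limit theorem: proof of Theorem \ref{thm llt}}\label{sec llt}

We identify $p_t$ with its density, and let $p=p_1$. By linearity, we may assume that $\phi(x)=f(x^{-1})$ is non-negative with integral one. Put $u_k=\mu^k*\phi$. We must show that, for every sequence $x_n=z_n\kappa_n$ in $G$,
\begin{equation}\label{goal}
n^{d/2}u_n(x_n)-p(\zeta_n)\to0,\qquad\text{where }\zeta_n=D_{1/\sqrt n}\,z_n.
\end{equation}
It suffices to find, inside any subsequence, a further one along which (\ref{goal}) holds. So we pass to subsequences freely.

\medskip
\noindent{\bf Part 1.} Choice of a good time.

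By (\ref{ultra}), $\|u_k\|_2^2\lesssim k^{-d/2}$. By (\ref{telescope}), there is $k=k_n\in[n/3,2n/3]$ with $\mathcal E(u_k)\lesssim n^{-1-d/2}$. Let $s_1,s_2,\dots$ be independent with law $\varrho$. By Fatou's lemma, almost surely
\[
\liminf_{n}\ n^{1+d/2}\sum_i2^{-i}\|s_i\cdot u_{k_n}-u_{k_n}\|_2^2<\infty.
\]
Fix a realization with this property that generates a dense subgroup $\Gamma$ (Lemma \ref{lem dense}). Along a subsequence, $u_{k_n}$ satisfies assumption (ii) of Lemma \ref{lem periods} with $R_n=\sqrt n$. We may also assume that $k_n/n\to t$, that $\kappa_n$ converges, and that $\zeta_n$ converges or tends to infinity. Assumption (i) then follows from Lemma \ref{lem clt}.

\medskip
\noindent{\bf Part 2.} Insertion of a density at time $k$.

Let $0\le\psi\in C_c(N)$ be $K$-invariant, with integral one and support in $\{\|z\|_*\le\delta\}$. Define
\[
\psi_n(x)=c_nn^{-d/2}\psi(D_{1/\sqrt n}\,\bar x),
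\]
where $c_n$ makes $\psi_n$ a probability density on $G$. By (\ref{riemann}), $c_n\to1$. Let $h_n=u_k-\psi_n*u_k$. Lemma \ref{lem periods} shows that $\limsup_n\|h_n\|_1$ tends to zero with $\delta$.

We have $h_n=\pi*\phi$, where $\pi$ has total variation at most $2$. Averaging (\ref{right}) over $v\in O$ gives
\[
|h_n|\le\frac{|h_n|*1_O}{m(O)}+|\pi|*\omega_O.
\]
Convolve on the left with $\mu^{n-k}$ and apply (\ref{ultra}). For all small $O$,
\[
n^{d/2}\|\mu^{n-k}*h_n\|_\infty\lesssim\frac{\|h_n\|_1}{m(O)}+\|\omega_O\|_\infty.
\]
Let $n\to\infty$, then $\delta\to0$, and then shrink $O$. We obtain
\begin{equation}\label{insert}
\lim_{\delta\to0}\limsup_n\ n^{d/2}\big\|u_n-\mu^{n-k}*\psi_n*u_k\big\|_\infty=0.
\end{equation}

\medskip
\noindent{\bf Part 3.} Passage to the limit.

Let $X,Y$ be independent, with laws $\mu^{n-k}$ and $u_k\,dm$. Put $a=\overline X$ and $b=\overline{Y^{-1}}$. Since $G$ is unimodular and $\psi$ is $K$-invariant,
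\[
n^{d/2}\,\mu^{n-k}*\psi_n*u_k(x_n)=n^{d/2}\,\E\,\psi_n(X^{-1}x_nY^{-1})
=c_n\,\E\,\psi\Big(D_{1/\sqrt n}\big(a^{-1}z_n\,\kappa_n(b)\big)\Big).
\]
By Lemma \ref{lem clt}, $D_{1/\sqrt n}\,a$ and $D_{1/\sqrt n}\,\kappa_n(b)$ converge in law to $p_{1-t}$ and $\check p_t$. Neither $\kappa_n$ nor the bounded independent factor of $Y$ coming from $\phi$ affects the limit, because $\check p_t$ is $K$-invariant.

If $\zeta_n\to\infty$, the expectation tends to zero by tightness. Also $p(\zeta_n)\to0$, so (\ref{insert}) gives (\ref{goal}). If $\zeta_n\to\zeta$, the convergence of the group laws shows that the expectation tends to $(p_{1-t}*\psi*p_t)(\zeta)$, with convolution in $N_\infty$. As $\delta\to0$ we have $\psi*p_t\to p_t$ in $L^1$, and $p_{1-t}$ is bounded. So this value tends to $p(\zeta)$, and (\ref{insert}) again gives (\ref{goal}). Theorem \ref{thm llt} is proved.

\begin{remark}\label{rem lamp}
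Corollary \ref{cor llt} can fail for general test functions. Let $G=(\Z/2)^{\Z^3}\rtimes\Z^3$, an extension of $\Z^3$ by a compact group of lamps. Let $\mu$ be uniform on $e$, the switch of the lamp at $0$, and the six unit translations. Let $q_n$ be the law of the position at time $n$. Given that this position is $0$, the probability that the site $z$ was visited is at most
\[
\sum_kq_k(z)q_{n-k}(z)/q_n(0)\lesssim\sum_kq_k(z).
\]
For a distant $z$, the lamp at $z$ is therefore on with conditional probability less than $1/4$, for every $n$. The Haar measure would give $1/2$.
\end{remark}

\section{Consequences: proofs of Theorem \ref{thm motions} and Corollary \ref{cor rat}}\label{sec cons}

\begin{proof}[Proof of Theorem \ref{thm motions}]
Take $G=\tG=\R^d\rtimes SO(d)$. It has no non-zero continuous homomorphism to $\R$, so $\mu$ is centered. The operator $\mathcal L$ is a positive multiple of the Laplacian. Apply Theorem \ref{thm llt} to the test function $g\mapsto f(g(x_0))$, with $x$ the translation by $v$.
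\end{proof}

\begin{proof}[Proof of Corollary \ref{cor rat}]
By Theorem \ref{thm llt}, $\sum_n\mu^n(O)=\infty$ for every neighborhood $O$ of $e$. So the walk is recurrent and $F$ is conservative. A conservative skew product with independent steps is ergodic when the maps have no common non-trivial invariant set \cite{Wo}. That is the case here, since $\supp\mu$ generates a dense subgroup.

The rest is the second moment computation of \cite{CLP}. Let $A$ be a compact neighborhood of $e$, $E=G^\N\times A$, and $\widehat m=\mu^{\otimes\N}\times m$. Theorem \ref{thm llt}, applied to $g\mapsto m(A\cap g^{-1}A)$, gives
\[
\widehat m(E\cap F^{-i}E)=(1+o(1))\,p(0)\,m(A)^2\,i^{-d/2}.
\]
Independence and Theorem \ref{thm conc} give $\widehat m(E\cap F^{-i}E\cap F^{-j}E)\lesssim i^{-d/2}(j-i)^{-d/2}$ for $0<i<j$. So the number $\mathcal R_n$ of visits to $E$ up to time $n$ satisfies $\int_E\mathcal R_n^2\lesssim(\int_E\mathcal R_n)^2$, which is rational ergodicity \cite[\S3.3]{Aa}. The return sequence is $m(A)^{-2}\int_E\mathcal R_n=(1+o(1))\,p(0)\sum_{i\le n}i^{-d/2}$.
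\end{proof}

\begin{remark}
For a non-centered $\mu$, Theorem \ref{thm conc} still holds, but the true exponent can be larger, as \cite{BB} shows for nilpotent groups. We do not know how to adapt Lemma \ref{lem periods} to the scaling of that case.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Aa} J. Aaronson, {\it An introduction to infinite ergodic theory}, Amer. Math. Soc., 1997.

\bibitem{Al1} G. Alexopoulos, {\it Centered densities on Lie groups of polynomial volume growth}, Probab. Theory Related Fields 124 (2002).

\bibitem{Al2} G. Alexopoulos, {\it Random walks on discrete groups of polynomial volume growth}, Ann. Probab. 30 (2002).

\bibitem{BH} M. Barlow and B. Hambly, {\it Parabolic Harnack inequality and local limit theorem for percolation clusters}, Electron. J. Probab. 14 (2009).

\bibitem{BB} T. B\'enard and E. Breuillard, {\it Local limit theorems for random walks on nilpotent Lie groups}, arXiv preprint, 2023.

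\bibitem{Br1} E. Breuillard, {\it Random walks on Lie groups}, survey notes, 2004.

\bibitem{Br2} E. Breuillard, {\it Local limit theorems and equidistribution of random walks on the Heisenberg group}, Geom. Funct. Anal. 15 (2005).

\bibitem{Br3} E. Breuillard, {\it Geometry of locally compact groups of polynomial growth and shape of large balls}, Groups Geom. Dyn. 8 (2014).

\bibitem{CLP} P. Cirilo, Y. Lima and E. Pujals, {\it Ergodic properties of skew products in infinite measure}, arXiv preprint, 2012.

\bibitem{CSC} T. Coulhon and L. Saloff-Coste, {\it Isop\'erim\'etrie pour les groupes et les vari\'et\'es}, Rev. Mat. Iberoamericana 9 (1993).

\bibitem{DN} C. Dawson and M. Nielsen, {\it The Solovay--Kitaev algorithm}, arXiv:quant-ph/0505030.

\bibitem{DH} P. Diaconis and R. Hough, {\it Random walk on unipotent matrix groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem{EK} S. Ethier and T. Kurtz, {\it Markov processes: characterization and convergence}, Wiley, 1986.

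\bibitem{Gr} M. Gromov, {\it Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981).

\bibitem{Gu1} Y. Guivarc'h, {\it Croissance polynomiale et p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France 101 (1973).

\bibitem{Gu2} Y. Guivarc'h, {\it \'Equir\'epartition dans les espaces homog\`enes}, in Lecture Notes in Math. 532, Springer, 1976.

\bibitem{Ho} R. Hough, {\it The local limit theorem on nilpotent Lie groups}, Probab. Theory Related Fields 174 (2019).

\bibitem{Kak} S. Kakutani, {\it Random ergodic theorems and Markoff processes with a stable distribution}, Proc. Second Berkeley Symposium, 1951.

\bibitem{Kaz} D. Kazhdan, {\it Uniform distribution on a plane}, Trudy Moskov. Mat. Obshch. 14 (1965).

\bibitem{KM} D. Kleinbock and G. Margulis, {\it Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).

\bibitem{Lo2} V. Losert, {\it On the structure of groups with polynomial growth II}, J. London Math. Soc. 63 (2001).

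\bibitem{Lo3} V. Losert, {\it On the structure of groups with polynomial growth III}, J. Algebra 554 (2020).

\bibitem{Ra} A. Raugi, {\it Th\'eor\`eme de la limite centrale pour un produit semi-direct d'un groupe de Lie r\'esoluble simplement connexe de type rigide par un groupe compact}, in Lecture Notes in Math. 706, Springer, 1979.

\bibitem{St} C. Stone, {\it A local limit theorem for nonlattice multi-dimensional distribution functions}, Ann. Math. Statist. 36 (1965).

\bibitem{SV} D. Stroock and S. R. S. Varadhan, {\it On the support of diffusion processes with applications to the strong maximum principle}, Proc. Sixth Berkeley Symposium, 1972.

\bibitem{Va} P. Varj\'u, {\it Random walks in Euclidean space}, Ann. of Math. 181 (2015).

\bibitem{VSC} N. Varopoulos, L. Saloff-Coste and T. Coulhon, {\it Analysis and geometry on groups}, Cambridge Univ. Press, 1992.

\bibitem{Wo} J. Wo\'s, {\it Random ergodic theorems for sub-Markovian operators}, Studia Math. 74 (1982).

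\end{thebibliography}

\end{document}
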